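# Rational equivariant rigidity for all compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every compact Lie group $G$, the triangulated structure of the rational $G$-equivariant stable homotopy category determines the homotopy theory of rational $G$-spectra. This answers a question of Barnes and Roitzheim, who proved it for finite groups, profinite groups and the circle.

## 1. Introduction

**Previous results.** Schwede [Sc] proved that the stable homotopy category is *rigid*: it has only one model. Barnes and Roitzheim [BR] proved rigidity of $\mathrm{Ho}(\mathrm{Sp}^G_{\mathbb Q})$ for $G$ finite, profinite or $S^1$. The circle case rests on work of Shipley [Sh1]. They left the other compact Lie groups as an open question, and to my knowledge no case of rank at least two has been settled since.

For finite groups, Patchkoria [Pa] and Patchkoria–Roitzheim [PR] proved $2$-local and $v_1$-local rigidity at the prime $2$, among models that already carry a $G$-equivariant structure. Algebraic models are known for tori [GS2], $O(2)$ [Ba], $SO(3)$ [Ked] and some other groups, but they do not give uniqueness. They consist of differential objects in a graded abelian category, so the uniqueness theorem for derived categories [CNS] does not cover them. In general, a triangulated category over a field can have several enhancements [RSV].

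**New result.** We answer the question in full.

**Theorem A.** *Let $G$ be any compact Lie group.*

1. *A stable $\infty$-category whose homotopy category is triangulated equivalent to $\mathrm{Ho}(\mathrm{Sp}^G_{\mathbb Q})$ is equivalent to $\mathrm{Sp}^G_{\mathbb Q}$.*
2. *A proper, cofibrantly generated, simplicial, stable model category whose homotopy category is triangulated equivalent to $\mathrm{Ho}(\mathrm{Sp}^G_{\mathbb Q})$ is Quillen equivalent to rational $G$-spectra.*

No monoidal or equivariant structure is assumed on the other model, and no algebraic model is used.

**Outline.** Hodge theory puts a weight grading on $\mathrm{Sp}^G_{\mathbb Q}$ (§2). The pure compact objects generate, and they form a dg category $B$ (§§3–4). Using algebraic K-theory, we show that a homogeneous Hochschild cocycle of $B$ vanishing in arities $\le2$ is a coboundary (§§5–6). Any other model is a deformation of $B$ that changes only operations of arity $\ge3$, so the deformation is trivial (§7).

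The principle that purity implies formality is due to Deligne, Griffiths, Morgan and Sullivan; see [CH]. Our injective objects are modelled on those of Greenlees [Gr]. For the arity filtration and its relation to deformations, see [Lo, NS].

## 2. A weight grading on rational $G$-spectra

### 2.1. Conventions

Complexes are cohomological, and $[X,Y]$ denotes morphisms in a homotopy category. Let $\mathcal V$ be the derived $\infty$-category of rational complexes with an extra $\mathbb Z$-grading, the *weight*. The *level* of a homogeneous element is its degree minus its weight.

Let $\mathbb Q\langle w\rangle$ be $\mathbb Q$ in degree $-w$ and weight $-w$. Tensoring with it is called *twisting*. A presentable $\mathcal V$-linear category has mapping objects $\underline{\mathrm{Hom}}(X,Y)\in\mathcal V$, whose cohomology in weight $w$ and level $s$ is $[X,Y\langle w\rangle[s]]$.

A *weight lift* is a colimit-preserving functor $v$, linear over $\mathcal V\to D(\mathbb Q)$, that takes a set of compact generators to a set of compact generators and satisfies
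$$\bigoplus_w[X,Y\langle w\rangle[-w]]\cong[vX,vY]\qquad(X\text{ compact}).\tag{2.1}$$
Its right adjoint then satisfies
$$v_*vY\simeq\bigoplus_wY\langle w\rangle[-w].\tag{2.2}$$
So $Y$ is a natural retract of $v_*vY$. Hence $v$ is faithful on homotopy categories, detects equivalences and detects compactness. By (2.1), if a linear left adjoint preserves compact objects and commutes with weight lifts, then its right adjoint commutes with them too.

### 2.2. Construction

Cirici and Horel [CH, §§4–6] lift rational singular chains, as a symmetric monoidal functor, to a functor $\widetilde C_*\colon\mathrm{Sm}\to\mathcal V$ on smooth complex varieties. The grading splits Deligne's weight filtration. In particular $H_{2n-1}(\mathbb C^n\setminus0)$ has weight $-2n$.

Subgroups are always closed. Let $\mathrm{Sm}_G$ be the category of smooth varieties with an action of the complexification $G_{\mathbb C}$. Writing $\mathcal P$ for presheaves of spaces, form the symmetric monoidal category
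$$\mathcal P(\mathrm{Sm}_G)\otimes_{\mathcal P(\mathrm{Sm})}\mathcal V.$$
For $K\le G$, the functor $X\mapsto X^{K_{\mathbb C}}$ induces a symmetric monoidal, colimit-preserving functor $\phi^K$ from this category to $\mathcal V$. It is corepresented by $G_{\mathbb C}/K_{\mathbb C}$. Indeed, the adjunction between $-\times G_{\mathbb C}/K_{\mathbb C}$ and fixed points is $\mathrm{Sm}$-linear, so it survives passage to presheaves and base change.

Let $\mathcal N$ be the quotient by the tensor ideal $\bigcap_K\ker\phi^K$. The twists of the orbits are compact generators of $\mathcal N$, and
$$\underline{\mathrm{Hom}}(G_{\mathbb C}/K_{\mathbb C},X)=\widetilde C_*(X^{K_{\mathbb C}}).$$
The inclusion $G/K\to G_{\mathbb C}/K_{\mathbb C}$ is a $G$-homotopy equivalence. Taking complex points therefore makes $\mathcal N$ a weight lift of the $D(\mathbb Q)$-valued presheaves on the orbit category of $G$.

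For a complex representation $V$, put $S^V=\mathrm{cofib}((V\setminus0)\to1)$. This object is compact, and the cyclic permutation of its tensor cube is homotopic to the identity, because both statements hold after $v$. Define
$$\mathcal C=\mathcal C_G=\mathcal N[(S^V)^{-1}\text{ for all }V].$$
By [Ro, §2], $\mathcal C$ is the filtered colimit of copies of $\mathcal N$ along tensoring with spheres. The same construction on the presheaf category gives $\mathrm{Sp}^G_{\mathbb Q}$ [GM, Appendix C]. We obtain a symmetric monoidal weight lift
$$v\colon\mathcal C\to\mathrm{Sp}^G_{\mathbb Q}.$$
After tensoring with spheres, each compact object of $\mathcal C$ comes from a compact object of $\mathcal N$. Compact objects are dualizable, with duals written $DX$, and they form an essentially countable homotopy category. These last two facts follow from the same facts after $v$.

### 2.3. Borel objects

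Let $W$ be a compact Lie group of rank $c$, with identity component $W_e$. Using only $\phi^1$ in the construction of $\mathcal N$ gives a symmetric monoidal weight lift $\mathcal B(W)$ of $\mathrm{Fun}(BW,D(\mathbb Q))$. It is the category of $\widetilde C_*(W_{\mathbb C})$-modules in $\mathcal V$.

Homotopy fixed points of objects with finite-dimensional cohomology commute with $v$. This holds because the bar resolution of $1$ has compact skeleta with increasingly connected quotients.

Put $\pi=\pi_0W$, $A=H^*(BW_e)$ and $R=A\rtimes\pi$. Let $\mathfrak m\subset A$ be the augmentation ideal. Modules over $R$ are graded by weight. The following is a graded form of [GS1].

**Lemma 2.1.** *The functor $U\mapsto U^{hW_e}$ identifies objects of $\mathcal B(W)$ having finite-dimensional cohomology with perfect complexes of $R$-modules, levels corresponding to cohomological degrees. Compact objects correspond to complexes with finite-length cohomology. Hence $\mathcal B(W)\simeq D_{\rm tors}(R)$, and this last equivalence sends a finite-dimensional $U$ to $R\Gamma_{\mathfrak m}(U^{hW_e})$.*

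*Proof.* The ring $A$ lies in level $0$. Indeed, it embeds in $H^*(BT)$ for a maximal torus $T$, and that ring is generated by Euler classes $1\to S^\chi\simeq\mathbb Q\langle2\rangle$.

Postnikov towers show that the twists of $\mathbb Q[\pi]$ thickly generate the finite-dimensional objects. Their graded endomorphism ring is $R$, in level $0$. Morita theory gives the first claim.

The object $D_W$ coinduced from $\mathbb Q$ corresponds to $R/\mathfrak mR$. Its twists are compact generators, since $vD_W=C^*(W)$ is one by Poincaré duality. The remaining claims follow by Ind-completion. ∎

Throughout, $\rho$ denotes a twist of a finite-dimensional rational representation of $\pi$. In $D_{\rm tors}(R)$, the object $\rho[c]$ is the injective module $H^c_{\mathfrak m}(A)\otimes\rho$. Every finite-length module embeds in a finite sum of such modules.

### 2.4. Strata

Let $W_K=N_G(K)/K$, $c(K)=\operatorname{rank}W_K$ and $r=\operatorname{rank}G$. Write $A_K$ and $R_K$ for the rings attached to $W_K$. Fixed-point varieties give symmetric monoidal lifts $\Phi^K\colon\mathcal C\to\mathcal B(W_K)$ of geometric fixed points. The *support* of $X$ is the set of $K$ with $\Phi^KX\ne0$.

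The standard facts about isotropy separation (see [AMR]) hold in $\mathcal C$, since they can be checked after $v$:

* The objects supported in a family $\mathcal F$ form a tensor ideal, generated by the twists of the orbits with isotropy in $\mathcal F$. Its colocalization $\Gamma_{\mathcal F}$ does not change $\Phi^K$ for $K\in\mathcal F$.
* The functor $\Phi^K$ is an equivalence from the objects supported on the conjugacy class of $K$ to $\mathcal B(W_K)$. We write $\iota_K$ for its inverse.

Well-order the conjugacy classes $(K_\alpha)$ compatibly with subconjugacy. Let $\Gamma_\alpha$ be the colocalization for the family $\{K_\beta:\beta<\alpha\}$. Every $X$ has the continuous, exhaustive *isotropy filtration* $\Gamma_\alpha X$, with layers $\iota_K\Phi^KX$.

Call $M\in\mathcal C$ **split** if every $\Phi^KM$ is a sum of objects $\rho[-j]$. The integers $j$ that occur are the *levels of $M$*. The unit is split of level $0$. Tensor products of split objects are split, and their levels add.

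## 3. Pure objects

For compact $X$ put $h_KX=(\Phi^KX)^{h(W_K)_e}$. This is a perfect complex over $R_K$, with cohomology modules $h^i_KX$. Call $X$ **pure** if it is compact and $h^i_KX=0$ for all $K$ and all $i\neq0$.

The group $Z=C_G(K)_e$ surjects onto $(W_K)_e$. Thus $H^*(BZ)$ is faithfully flat over $A_K$, and
$$(\Phi^KX)^{hZ}\simeq H^*(BZ)\otimes_{A_K}h_KX.\tag{3.1}$$

**Lemma 3.1.**

1. *Pure objects thickly generate the compact objects.*
2. *For compact $X$ there is a natural isomorphism $[X,\iota_KU]\cong\mathrm{Hom}_{D(R_K)}(h_KX,U)$. If $h_KX$ has finite-length cohomology, it is given by $\Phi^K$.*
3. *If $U$ is a torsion $R_K$-module, then $\iota_KU$ is a filtered colimit of pure objects supported on subconjugates of $K$.*

*Proof.* (1) Restriction has a right adjoint $\mathrm{coind}\colon\mathcal C_K\to\mathcal C$. It commutes with $v$ and preserves colimits. By the Wirthmüller isomorphism it preserves compact objects.

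Let $V$ be a complex $K$-representation, let $H\le G$, and put $Z=C_G(H)_e$. The manifold $(G/K)^H$ is a finite disjoint union of orbits $Zg_iK$. Put $H_i=g_i^{-1}Hg_i$ and $S_i=K\cap g_i^{-1}Zg_i$. The counit gives a map
$$(\Phi^H\mathrm{coind}\,S^V)^{hZ}\to\prod_i(S^{V^{H_i}})^{hS_i}.$$
It is an equivalence: after $v$, it comes by duality from the decomposition of $\Phi^H(G_+\wedge_KS^{-V})$ along these orbits. The target lies in level $0$, so $\mathrm{coind}\,S^V$ is pure by (3.1). For $V=0$ these objects are the duals of the orbits, whose twists generate.

(2) Let $\widetilde E\in\mathcal C_K$ be the colimit of the $S^V$ along an exhausting sequence of representations with $V^K=0$. Put $k=\mathrm{coind}\,\widetilde E$. Then $k$ is supported on the class of $K$, and
$$[X,k]=[\mathrm{res}\,X,\widetilde E]=[\Phi^KX,\mathbb Q]_{\mathcal V}=[\Phi^KX,D_{W_K}].$$
Thus $k=\iota_KD_{W_K}$, and $\Phi^K$ gives the asserted isomorphism for compact $U$. Pass to filtered colimits in $U$. If $h_KX$ has finite-length cohomology then $\Phi^KX$ is compact, which gives the last assertion.

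(3) Let $\mathcal K$ be the class of filtered colimits in question. An object lies in $\mathcal K$ exactly when every map to it from a compact object factors through a pure object with the stated support. So $\mathcal K$ is closed under twists, retracts and filtered colimits.

It is also closed under extensions $J'\to J\to J''$. A map from a compact object to $J$ lifts to the pullback of $J$ along some $P''\to J''$, with $P''$ one of the allowed pure objects. The connecting map $P''\to J'[1]$ factors through a term of the system defining $J'[1]$. The pullback is therefore a filtered colimit of extensions of allowed pure objects.

Finally, $k\in\mathcal K$. Every torsion module is obtained from $R_K/\mathfrak mR_K$ by the operations above. ∎

Give the set of subgroups the Hausdorff topology, in which it is compact. By the Montgomery–Zippin theorem [Br, II.5], a subgroup close to $K$ is conjugate, by an element close to $1$, to a subgroup of $K$.

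**Lemma 3.2.** *Let $X$ be compact and $i\in\mathbb Z$.*

1. *If $H\le K$ then $c(H)\ge c(K)$. Hence $\{K:c(K)\le j\}$ is compact for each $j$.*
2. *The set $\{K:h^i_KX=0\}$ is open.*
3. *If $h^i_LX=0$ whenever $c(L)<c(K)$, then $h^i_KX$ has finite length.*

*Proof.* (1) The Lie algebra $\mathfrak g^K/\mathfrak k^K$ of $W_K$ is a subquotient of $\mathfrak g^H/\mathfrak h^H$. So $c(H)\ge c(K)$, and the set in question is closed by Montgomery–Zippin.

Tensoring with $S^V$ changes $h_KX$ only by a twist and a character of $\pi_0W_K$. For (2) and (3) we may therefore take $X$ to be a compact object of $\mathcal N$. It then lies in the thick subcategory generated by the twists of finitely many orbits.

(2) The group $K$ has finitely many orbit types on $\mathfrak g$ and on each of the corresponding manifolds $G/H$. For $L\le K$ sufficiently close to $K$, it follows that $\mathfrak g^L=\mathfrak g^K$ and $(G/H)^L=(G/H)^K$. So $Z=C_G(K)_e=C_G(L)_e$, and the inclusion of fixed points $\phi^KX\to\phi^LX$ is an equivalence in $\mathcal B(Z)$. Apply (3.1).

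(3) Let $T\le W_K$ be a maximal torus, $S\le T$ a circle, and $L\le G$ the preimage of $S$. The image of $C_G(L)_e$ in $W_K$ commutes with $S$, so $c(L)\le c(K)-1$. Thus $T/S$ is a maximal torus of $W_L$, and $H^*(BT)$ is flat over $A_L$. By hypothesis, $(\phi^LX)^{hT}$ has no cohomology in level $i$.

By the Borel localization theorem, $(\phi^LX)^{hT}\to(\phi^KX)^{hT}$ becomes an equivalence after inverting the Euler classes of the characters nontrivial on $S$. These classes have level $0$. So this localization kills $H^*(BT)\otimes_{A_K}h^i_KX$.

Every prime of $H^*(BT)$ other than the augmentation ideal avoids these Euler classes for some $S$. The finitely generated module $h^i_KX$ therefore has finite length. ∎

**Lemma 3.3.** *Let $X,Y$ be pure and $M$ split. Then $[X,Y\otimes M]=0$ if $M$ has no levels in $[-2r,0]$. In particular, $[X,Y[s]]=0$ unless $0\le s\le2r$.*

*Proof.* By the isotropy filtration we may take $M=\iota_K\rho[-j]$. The group is then
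$$H^{-j}R\mathrm{Hom}_{R_K}\big(h_KX,\,R\Gamma_{\mathfrak m}(h_KY\otimes\rho)\big).$$
Both derived functors have cohomological dimension at most $c(K)\le r$. ∎

**Lemma 3.4.** *Let $X,Y_1,\dots,Y_n$ be compact objects on which $h^i_K$ vanishes for all $K$ and all $i<0$. Let $M$ be split with levels $\le0$, and let $g_a\colon Y_a\to X\otimes M[1]$ be maps. Then there is a map $X\to P$, with $P$ pure, which is injective on every $h^0_K$ and makes all composites $Y_a\to P\otimes M[1]$ zero.*

*Proof.* We construct by induction on $j$ a map $X\to P$ that kills the $g_a$ and is injective on $h^0_K$ whenever $c(K)<j$. For $j=0$ take $P=0$. The case $j=r+1$ is the lemma.

Given the map for $j$, its kernel on $h^0_K$ is $N_K=h^0_K\mathrm{fib}(X\to P)$. Fix $K$ with $c(K)\le j$. By Lemma 3.2(3), $N_K$ has finite length. Embed it in a finite sum $J$ of injective modules $\rho[c(K)]$, and extend the embedding to $h^0_KX$. By Lemma 3.1(2), the extension is realized by a map $X\to\iota_KJ$.

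The object $J\otimes\Phi^KM[1]$ is a sum of injective modules in negative degrees. So $[Y_a,\iota_KJ\otimes M[1]]=0$. By Lemma 3.1(3) and compactness, $X\to\iota_KJ$ factors through a map $X\to P_K$ that has pure target and kills the $g_a$.

Now $X\to P\oplus P_K$ is injective on $h^0_K$. By Lemma 3.2(2), applied to its fibre, it is injective on $h^0_L$ for all $L$ near $K$. Finitely many such neighbourhoods cover $\{c\le j\}$. Add the corresponding objects $P_K$ to $P$. ∎

## 4. Split objects

**Lemma 4.1.** *Every split $M$ fits into a triangle $M'\to M\to M''$ of split objects, where $M'$ has levels $\le0$ and $M''$ has levels $\ge1$. Every map $M_1\to M_2$ of split objects lifts to a map $M_1'\to M_2'$.*

*Proof.* We first prove:

$(*)$ *If $N$ is split with levels $\ge0$, and $\Phi^KN$ has levels $\ge1$, then $[\iota_K\rho,N]=0$.*

We may replace $N$ by its colocalization at the subconjugates of $K$. Put $c=c(K)$. By Lemma 3.2(1), each $\Phi^LN[c]$ is a sum of injective modules in degrees $\ge0$. Degree $0$ can occur only if $c(L)=c$ and $L$ is not conjugate to $K$.

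Write $\iota_K\rho[c]$ as a filtered colimit of pure objects $P$ as in Lemma 3.1(3). The mapping spaces from $P$ to $N[c]$ are discrete, by Lemma 3.1(2) and the isotropy filtration. So it suffices to show that each composite $f\colon P\to\iota_K\rho[c]\to N[c]$ vanishes.

Suppose $f\neq0$, and lift it to the earliest possible stage of the isotropy filtration. We get a nonzero map $P\to\iota_L\Phi^LN[c]$ for some $L$. Hence $c(L)=c$ and $L$ is not conjugate to $K$. By the support of $P$ and Lemma 3.2(3), $h_LP$ has finite-length cohomology. Lemma 3.1(2) now gives $\Phi^Lf\ne0$. This contradicts $\Phi^L\iota_K=0$ and proves $(*)$.

Next we construct compatible triangles $M'_\alpha\to\Gamma_\alpha M\to M''_\alpha$ of the required kind, supported on $\{K_\beta:\beta<\alpha\}$. At limit ordinals take colimits. At $K=K_\alpha$, let $U$ be the part of $\Phi^KM$ in levels $\le0$. The composite
$$\iota_KU\to\Gamma_\alpha M[1]\to M''_\alpha[1]$$
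vanishes by $(*)$. Lift the first map to $M'_\alpha[1]$, and let $M'_{\alpha+1}$ be the fibre of the lift. It maps to $\Gamma_{\alpha+1}M$ as required.

Finally, $(*)$ and the isotropy filtration show that the mapping space from $M_1'$ to $M_2''$ is contractible. This gives the lifts of maps. ∎

For a vector space $V$, Brown representability gives $I_V\in\mathcal C$ with
$$[Y,I_V]=\mathrm{Hom}_{\mathbb Q}([1,Y],V).$$

**Lemma 4.2.** *The object $I_V$ is split.*

*Proof.* Define $I^G_V\in\mathrm{Sp}^G_{\mathbb Q}$ by the same formula. For compact $Y$, the sum (2.1) computing $[1,vY]$ is finite, by Lemmas 3.1(1) and 3.3. It follows that the canonical map $vI_V\to I^G_V$ is an equivalence.

Fix $K$. Choose a connected subgroup $Z\le C_G(K)$ that maps to $(W_K)_e$ by an isogeny. It acts on restriction $f^*\colon\mathrm{Sp}^G_{\mathbb Q}\to\mathrm{Sp}^K_{\mathbb Q}$ by symmetric monoidal automorphisms.

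Let $f^*\dashv f_*\dashv f^!$. The Wirthmüller isomorphism, in the form of [BDS], says that $f^!1$ is invertible and that the canonical map $f^!1\otimes f^*Y\to f^!Y$ is an equivalence. Also $f^!I^G_V\simeq I^K_V$, since $I^G_V$ is the value at $V$ of the second right adjoint of the unit functor from $D(\mathbb Q)$.

Both equivalences are constructed from adjunctions and the uniqueness of unit functors. They are therefore natural in the symmetric monoidal functor $f^*$. Thus
$$f^*I^G_V\simeq(f^!1)^{-1}\otimes I^K_V\quad\text{in }\mathrm{Fun}(BZ,\mathrm{Sp}^K_{\mathbb Q}),$$
with trivial action on $I^K_V$. Invertible objects of $\mathrm{Fun}(BZ,D(\mathbb Q))$ have trivial action. So $Z$ acts trivially on $\Phi^KI_V^G$.

Put $U=\Phi^KI_V$. We have shown that $H^*((vU)^{h(W_K)_e})\to H^*(vU)$ is onto. By (2.2), the same holds for $U$. A homogeneous $\pi_0W_K$-equivariant section gives an equivalence from a sum of objects $\rho[-j]$ to $U$. ∎

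## 5. Hochschild homology and K-theory

### 5.1. A criterion

Let $\mathcal D$ be a small, idempotent-complete, $\mathbb Q$-linear stable $\infty$-category. Let $m$ be a colimit-preserving endofunctor of $\mathrm{Ind}\,\mathcal D$. Write $HH(\mathcal D,m)$ for Hochschild homology with coefficients in the bimodule $\mathrm{map}(X,mY)$.

Let $\mathrm{Lace}(\mathcal D,m)$ be the category of pairs $(X,g\colon X\to mX)$ with $X\in\mathcal D$. Let $\mathrm{Nil}(\mathcal D,m)$ be its thick subcategory generated by the objects $zX=(X,0)$. We have
$$\mathrm{map}(zX,zY)=\mathrm{map}(X,Y)\oplus\mathrm{map}(X,mY)[-1].\tag{5.1}$$

**Lemma 5.1** (compare [HNS, §2]). *If some iterate $X\to m^NX$ of $g$ vanishes, then $(X,g)\in\mathrm{Nil}(\mathcal D,m)$.*

*Proof.* Work among pairs in $\mathrm{Ind}\,\mathcal D$, where $(X,g)$ and the objects of $z\mathcal D$ are compact. The right orthogonal of $z\mathcal D$ consists of the pairs $(Y,g')$ with $g'$ invertible.

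The mapping spectrum from $(X,g)$ to such a pair is the fibre of $1-\theta$ on $\mathrm{map}(X,Y)$, where $\theta(f)=g'^{-1}(mf)g$. Since $\theta$ is nilpotent, this fibre is zero. So $(X,g)$ lies in the localizing subcategory generated by $z\mathcal D$. Being compact, it lies in the thick one. ∎

We use three known results.

* There is a natural trace $K(\mathrm{Lace}(\mathcal D,m))\to HH(\mathcal D,m)$, sending $(X,g)$ to the class of the $0$-chain $g$. It identifies $HH$ with the linearization in $m$ of the source. This is the main theorem of [HNS], extending Dundas–McCarthy [DM].
* For a square-zero extension of connective dg $\mathbb Q$-algebras with connective ideal, rational relative K-theory is naturally relative cyclic homology, suspended once [Go].
* If $\mathcal T$ is a dense triangulated subcategory, an object lies in $\mathcal T$ exactly when its $K_0$-class comes from $K_0(\mathcal T)$ [Th].

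The trace on $\mathrm{Nil}$ extends to nonconnective K-theory $\mathbb K$ by delooping with Karoubi's suspension ring. Here we use that $\mathrm{Nil}$ commutes with tensoring by a $\mathbb Q$-algebra, by (5.1). Put
$$\widetilde{\mathbb K}(\mathcal D,m)=\mathrm{cofib}\big(\mathbb K(\mathcal D)\xrightarrow{z}\mathbb K(\mathrm{Nil}(\mathcal D,m))\big)\otimes\mathbb Q.$$
Let $\psi$ be the operator induced by multiplication by $2$ on $m$. It acts as $2$ on $HH$. Call $(\mathcal D,m)$ **good** if $\psi-2$ is invertible on the homotopy groups of the fibre of the trace $\widetilde{\mathbb K}\to HH$.

**Lemma 5.2.**

1. *A filtered union of good pairs, with the restricted bimodules, is good.*
2. *Let $\mathcal D_1\subset\mathcal D$ be thick, with idempotent-completed quotient $\mathcal D_2$. Suppose that $m$ preserves $\mathrm{Ind}\,\mathcal D_1$ and its right orthogonal. If two of the three resulting pairs are good, so is the third.*
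3. *Suppose that $\mathcal D$ has a set of thick generators for which each $\mathrm{map}(a,b)$ lies in degree $0$ and each $\mathrm{map}(a,mb)$ lies in degrees $\le-1$. Then $(\mathcal D,m)$ is good.*

*Proof.* (1) Both theories commute with filtered unions.

(2) By (5.1), $z$ takes localization triangles for $\mathcal D_1$ to localization triangles for $\mathrm{Nil}(\mathcal D_1,m)$. Comparing mapping spectra of generators shows that the three categories $\mathrm{Nil}$ form a localization sequence. So $\widetilde{\mathbb K}$ gives a cofibre sequence [BGT]. So does $HH$ [HSS, Theorem 3.4].

(3) By (1), we may assume that $\mathcal D=\mathrm{Perf}(S)$ for a discrete $\mathbb Q$-algebra $S$. By Lemma 5.1,
$$\mathrm{Lace}=\mathrm{Nil}=\mathrm{Perf}(S\oplus m[-1]).$$
By [Go], $\widetilde{\mathbb K}$ splits naturally according to the number $a\ge1$ of factors $m$ in the cyclic complex. On the $a$-th summand $\psi$ acts as $2^a$.

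The first summand is exact in $m$. The connectivity of the $a$-th summand is at least $a$ times that of $m$, so its linearization vanishes for $a\geq2$. The trace is therefore an equivalence on the first summand and zero on the others. ∎

For a full additive subcategory $\mathcal A$ of $\mathrm{Ho}(\mathcal D)$, define the *cocentre*
$$\mathrm{Coc}(\mathcal A)=\bigoplus_{X\in\mathcal A}[X,mX]\Big/\big\langle gf-(mf)g:\ f\colon X\to Y,\ g\colon Y\to mX\big\rangle.$$

**Proposition 5.3.** *Suppose that $(\mathcal D,m)$ is good and that every map $X\to mX$ with $X\in\mathcal D$ is nilpotent. Then $\mathrm{Coc}(\mathcal D)\to HH_0(\mathcal D,m)$ is an isomorphism.*

*Proof.* Put $\chi(X,g)=[g]$. This is additive on direct sums. Consider a cofibre sequence
$$(X,g)\xrightarrow{u}(X',g')\to zY.$$
The map of arrows $(g,g')\colon u\to mu$ is null on cofibres. Hence there is $\gamma\colon X'\to mX$ with $g=\gamma u$ and $g'=(mu)\gamma$, and so $[g]=[g']$.

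It follows that $\chi$ vanishes on the triangulated subcategory $\mathcal T$ generated by $z\mathcal D$. This subcategory is dense in $\mathrm{Nil}$. Suppose that $E$ and $E'$ have the same class in $K_0(\mathrm{Nil})/K_0(\mathcal T)$. By [Th], both $E\oplus E'[1]$ and $E'\oplus E'[1]$ lie in $\mathcal T$, so $\chi(E)=\chi(E')$.

Thus $\chi$ defines a homomorphism $\widetilde{\mathbb K}_0/(\psi-2)\to\mathrm{Coc}(\mathcal D)$. It is onto by Lemma 5.1. Its composite to $HH_0$ is induced by the trace, and is an isomorphism by goodness. ∎

### 5.2. Objects with an endomorphism

Let $\mathcal E=\mathrm{Nil}(\mathcal C^c,\langle1\rangle)$. Its objects are the pairs $(X,t)$ with $X$ compact and $t\colon X\to X\langle1\rangle$ nilpotent.

Let $\Lambda=\mathbb Q[\xi]/\xi^2$, with $\xi$ of degree $0$ and weight $-1$. By (5.1), $\mathrm{Ind}\,\mathcal E$ is the category of $\Lambda$-modules in $\mathcal C$. Here $zX=X\otimes\Lambda$, and the functor $q$ that forgets $t$ is $-\otimes_\Lambda\mathbb Q$. The linear dual of $\Lambda$ is $\Lambda^\vee\cong\Lambda\langle-1\rangle[1]$.

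For the rest of this section, fix a split $M$ with levels $\le0$, and put
$$m=-\otimes M\langle-1\rangle[1].$$
The shift $[1]$, supplied by $\Lambda^\vee$, is what lets us use Lemma 5.2(3).

**Proposition 5.4.** *The map $\mathrm{Coc}(\mathcal E)\to HH_0(\mathcal E,m)$ is an isomorphism.*

*Proof.* By Lemmas 3.1(1) and 3.3, for each $E\in\mathcal E$ we have $[E,m^NE]=0$ for large $N$. It remains to prove goodness.

Filter $\mathcal E$ by isotropy. By Lemma 5.2(1),(2) and transfinite induction, it suffices to treat each layer $\mathrm{Nil}(\mathcal B(W_K)^c,\langle1\rangle)$. By Lemma 2.1, this is the category of perfect complexes of graded $R_K[t]$-modules with finite-length cohomology. On it, $m$ is a sum of functors $\rho[j]\otimes-$ with $j\ge1$.

Choose a homogeneous system of parameters in the invariant ring $A_K^{\pi_0W_K}$, and add $t$ to get a list $f_1,\dots,f_n$. The functors $\rho\otimes-$ are defined on all complexes of graded $R_K[t]$-modules. They preserve projective modules, $f_i$-torsion objects and $f_i$-local objects.

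Let $S$ be any localization of $R_K[t]$ at some of the $f_i$. Then $\mathrm{Perf}(S)$ is good by Lemma 5.2(3). With subscripts denoting supports, there are localization sequences
$$\mathrm{Perf}(S)_{f_1,\dots,f_k}\to\mathrm{Perf}(S)_{f_1,\dots,f_{k-1}}\to\mathrm{Perf}(S[f_k^{-1}])_{f_1,\dots,f_{k-1}}.$$
By induction on $k$, all these categories are good. Take $S=R_K[t]$ and $k=n$. ∎

Let $\mathcal E^{[a,b]}$ consist of the $E$ with $h^i_K(qE)=0$ for all $K$ and all $i\notin[a,b]$. By Lemma 3.1(1), every object lies in some $\mathcal E^{[a,b]}$. Call the objects of $\mathcal E^{[0,0]}$ pure.

**Lemma 5.5.** *For $a<b$, the map $\mathrm{Coc}(\mathcal E^{[a+1,b]})\to\mathrm{Coc}(\mathcal E^{[a,b]})$ is an isomorphism.*

*Proof.* First, Lemma 3.4 holds in $\mathcal E$ for maps $E_i\to mE$. To see this, choose $qE\to P$ by that lemma. Its adjoint $E\to P\otimes\mathbb Q$, where $\xi$ acts trivially on $\mathbb Q$, kills the given maps. The $\Lambda$-module $\mathbb Q$ is the colimit of the skeleta $Q_k$ of its minimal free resolution, and
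$$qQ_k=\mathbb Q\oplus\mathbb Q\langle1\rangle\oplus\dots\oplus\mathbb Q\langle k\rangle.$$
By compactness, $E\to P\otimes Q_k$ has the required properties for large $k$.

For $E\in\mathcal E^{[a,b]}$, a *reduction* $i\colon E'\to E$ is the fibre of a map $E\to P[-a]$ that is injective on every $h^a_K$, with $P$ pure. Then $E'\in\mathcal E^{[a+1,b]}$. We have just shown that finitely many maps from objects of $\mathcal E^{[a,b]}$ to $mE$ factor through $mi$ for some reduction $i$.

Given $g\colon E\to mE$, write $g=(mi)\gamma$ and set
$$\tau(g)=[\gamma i]\in\mathrm{Coc}(\mathcal E^{[a+1,b]}).$$

*Independence of $\gamma$.* Two choices differ by $(m\partial)\epsilon$, where $\partial\colon P[-a-1]\to E'$ is the connecting map. We have $[(m\partial)\epsilon i]=[\epsilon i\partial]=0$.

*Independence of $i$.* Given two reductions through which $g$ factors, the direct sum of their targets gives a third one refining both. Write it as $ij$, with $g=m(ij)\gamma''$. Then $[(mj)\gamma''i]=[\gamma''ij]$, as required. Common reductions also show that $\tau$ is linear.

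*The relations.* Let $f\colon E\to F$ and $g\colon F\to mE$. Choose a reduction $j\colon F'\to F$, defined by $F\to P_F[-a]$. Choose a reduction $i$ of $E$ with $g=(mi)\gamma$, including $E\to F\to P_F[-a]$ as a component of its defining map. Then $fi=jf'$ for some $f'$, and
$$\tau(gf)=[\gamma jf']=[(mf')\gamma j]=\tau((mf)g).$$

So $\tau$ is well defined. It is inverse to the given map, because $[g]=[\gamma i]$ in the larger cocentre, and because we may take $P=0$ when $E\in\mathcal E^{[a+1,b]}$. ∎

Let $\mathfrak e$ be a dg model for the pure objects of $\mathcal E$. Let $F_kC_*(\mathfrak e,m)$ be the subcomplex of Hochschild chains of length $\le k$. Since $\mathfrak e$ generates $\mathcal E$, the whole complex computes $HH(\mathcal E,m)$.

**Corollary 5.6.** *The image of $H^0F_0C_*(\mathfrak e,m)\to H^0F_1C_*(\mathfrak e,m)$ maps isomorphically to $HH_0(\mathcal E,m)$.*

*Proof.* This image is the quotient of $\bigoplus_{E\in\mathfrak e}[E,mE]$ by graded commutators of morphisms of all degrees. By Lemma 5.5,
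$$\mathrm{Coc}(\mathcal E)=\operatorname{colim}_b\mathrm{Coc}(\mathcal E^{[b,b]}).$$
Each term surjects onto the image by $g[-b]\mapsto(-1)^b[g]$. The transition maps send $(mi)\gamma$ to $\gamma i$, where $i$ is a morphism between shifts of pure objects. They are therefore compatible with these surjections.

So the isomorphism of Proposition 5.4 factors through a surjection onto the image, and the claim follows. ∎

## 6. A vanishing theorem

Let $B=\bigoplus_wB_w$ be a weight-graded dg model for the pure objects of $\mathcal C$, with mapping complexes $\underline{\mathrm{Hom}}(X,Y)$. After forgetting weights, it models a set of compact generators of $\mathrm{Sp}^G_{\mathbb Q}$.

For $M\in\mathcal C$, let $B_M(X,Y)=\underline{\mathrm{Hom}}(X,Y\otimes M)$. Let $C_*(M)$ be the weight-zero part of the Hochschild chain complex of $B$ with coefficients in $B_M$. Let $F_kC_*(M)$ consist of the chains of length $\le k$.

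**Proposition 6.1.** *For split $M$ there is a natural section*
$$s_M\colon H^0C_*(M)\to H^0F_2C_*(M)$$
*of the canonical map. It commutes with the maps from $H^0F_0C_*(M)$ to its source and target.*

*Proof.* **Step 1: $M$ has levels $\le0$.** We choose an explicit model for $\mathfrak e$. Its objects are the twisted objects $(X,t\xi)$ over $B\otimes\Lambda$, where $t$ is a cocycle of degree $1$ and weight $1$ with nilpotent class. Its morphisms are those of weight $0$. The bimodule $m$ is the weight-zero part of $B_M\otimes\Lambda^\vee$, with twisted differential.

There is a chain map
$$\flat\colon C_*(\mathfrak e,m)\to C_*(M).$$
It inserts the elements $t\xi$ in all possible ways, as in the usual trace map for twisted objects. It then multiplies all factors from $\Lambda$ into $\Lambda^\vee$ and evaluates at $1$. Since $\xi^2=0$, at most one insertion survives. Hence $\flat(F_k)\subset F_{k+1}$.

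Let $1^*,\xi^*$ be the dual basis of $\Lambda^\vee$. Let $\Sigma\subset C_*(\mathfrak e,m)$ be the subcomplex spanned by two kinds of chains on the objects $(X,0)$:

* those with coefficient in $B_M1^*$ and all entries in $B_0$;
* those with coefficient in $B_M\xi^*$, one entry in $B_1\xi$, and all other entries in $B_0$.

The map $\flat$ identifies $\Sigma$ with the subcomplex of $C_*(M)$ in which all entries have weight $0$, except for at most one of weight $1$.

This subcomplex computes $H^*C_*(M)$. Indeed, the corresponding part of the bar resolution of $B$ is the cone of the first map in
$$B\otimes^L_{B_0}B_1\otimes^L_{B_0}B\to B\otimes^L_{B_0}B\to B.$$
Pure objects are closed under twists, so $B_i\otimes^L_{B_0}B_j\simeq B_{i+j}$. In weight $w$ the displayed sequence is therefore $B_w$ tensored with the short exact sequence
$$\mathbb Q[x^{\pm1}]\xrightarrow{x-1}\mathbb Q[x^{\pm1}]\to\mathbb Q.$$

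Define $s_M$ as the composite
$$H^0C_*(M)\cong H^0\Sigma\to HH_0(\mathcal E,m)\to H^0F_1C_*(\mathfrak e,m)\xrightarrow{\flat}H^0F_2C_*(M),$$
where the middle arrow comes from Corollary 5.6. This is a natural section. A $0$-cycle $g$ corresponds to the $0$-cycle $g\otimes1^*$ of $\Sigma$, so $s_M[g]=[g]$.

**Step 2: general $M$.** Take the triangle $M'\to M\to M''$ of Lemma 4.1. We claim that $H^iC_*(M'')=0$ for $i\le0$.

Filter $\mathcal C^c$ by isotropy, and use localization for weight-graded Hochschild homology. The layers are sums of complexes
$$R\Gamma_{\mathfrak m}\big(R\otimes^L_{R\otimes R^{\rm op}}(\rho\otimes R)\big)[-j],\qquad R=R_K,\quad j\ge1.$$
Here local cohomology is computed using an invariant system of parameters. The Koszul bimodule resolution of $R$ has length $c(K)$, and $R\Gamma_{\mathfrak m}(\rho\otimes R)$ lies in level $c(K)$. So these complexes have levels $\ge j\geq1$. This proves the claim.

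Thus $H^0C_*(M')\cong H^0C_*(M)$, and we define $s_M$ through $s_{M'}$. It is natural by Lemma 4.1. The compatibility with $F_0$ holds because $H^0F_0C_*(M'')=0$, by Lemma 3.3. ∎

Let $F^kC^*(B)$ be the complex of Hochschild cochains, of some fixed weight, whose components of arity $<k$ vanish.

**Theorem 6.2.** *In every weight, the map $H^*F^3C^*(B)\to H^*F^1C^*(B)$ is zero.*

*Proof.* Let $\mathbb L=\int^{X\in B}X\otimes DX\in\mathcal C$ be the $\mathcal V$-linear coend. Its bar construction has skeleta $\mathbb L_k$, with layers
$$\bigoplus B(X_0,X_1)\otimes\dots\otimes B(X_{k-1},X_k)\otimes X_0\otimes DX_k\,[k].$$
Then $\mathrm{map}(1,\mathbb L_k\otimes M)=F_kC_*(M)$. Maps from $\mathbb L/\mathbb L_{k-1}$ to twists and shifts of $1$ compute $H^*F^kC^*(B)$.

Let $N$ be a twist of a shift of $1$, and let $\eta\colon\mathbb L/\mathbb L_2\to N[1]$. We must show that $\eta$ vanishes on $\mathbb L/\mathbb L_0$. Form the triangle
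$$N\to F\to\mathbb L\to N[1]$$
determined by $\eta$. It comes with a lift $j\colon\mathbb L_2\to F$.

For split $M$, the sections $js_M$ and $js_{M[-1]}$ show that
$$0\to[1,N\otimes M]\to[1,F\otimes M]\to[1,\mathbb L\otimes M]\to0$$
is naturally split exact. Let $r_M$ be the associated retraction. By Proposition 6.1, $r_M$ kills the image of $[1,\mathbb L_0\otimes M]$.

We extend $r$ to an arbitrary $X\in\mathcal C$. Put $I(X)=I_V\otimes N^{-1}$, where $V=[1,N\otimes X]$. This object is split by Lemma 4.2. The natural map $X\to I(X)$ is injective on $[1,N\otimes-]$. If $X'$ is its cofibre, then
$$0\to[1,N\otimes X]\to[1,N\otimes I(X)]\to[1,N\otimes I(X')]$$
is exact. So $r_{I(X)}$ and $r_{I(X')}$ induce a natural retraction
$$r_X\colon[1,F\otimes X]\to[1,N\otimes X],$$
which still kills the image of $[1,\mathbb L_0\otimes X]$.

Taking $X=DY$ gives a natural transformation $[Y,F]\to[Y,N]$ on compact objects $Y$. When the compact objects form an essentially countable category, every such transformation is induced by a map [Ne]. We obtain $r\colon F\to N$.

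The object $N$ is compact and $\mathbb L_0$ is a sum of compact objects. Hence $r$ is the identity on $N$ and zero on $\mathbb L_0$. The triangle $N\to F/\mathbb L_0\to\mathbb L/\mathbb L_0\to N[1]$ therefore splits, as required. ∎

Theorem 6.2 also holds for any weight-graded minimal $A_\infty$-model of $B$. Indeed, a quasi-isomorphism that is the identity on objects gives a zigzag of filtered quasi-isomorphisms of Hochschild complexes.

## 7. Proof of Theorem A

### 7.1. Injective resolutions

We use a form of Keller's countable envelope of an exact category. Call a map of pure objects *admissible* if its cofibre is pure. Call the colimit of a sequence of admissible maps *ind-pure*. Call an ind-pure object $I$ *injective* if $[P,I[s]]=0$ for all pure $P$ and all $s>0$.

**Lemma 7.1.** *Every pure $X$ has triangles*
$$X^s\to I_X^s\to X^{s+1}\to X^s[1]\qquad(0\le s\le2r),$$
*with $X^0=X$, $X^{2r+1}=0$, all $X^s$ ind-pure and all $I_X^s$ injective. For $Y$ ind-pure and $I$ injective,*
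$$[Y,I[s]]=0\quad(s\neq0),\qquad[vY,vI[n]]=[Y,I\langle n\rangle].\tag{7.1}$$

*Proof.* By Lemma 3.4, a class in $[P,P'[s]]$, with $P,P'$ pure and $s>0$, is killed by some admissible map out of $P'$.

Let $Y=\operatorname{colim}Y_k$ be ind-pure. Put $P_0=Y_0$, and choose admissible maps
$$P_k\sqcup_{Y_k}Y_{k+1}\to P_{k+1}$$
so that every class in every $[P,P_k[s]]$ with $s>0$ is eventually killed. This is possible by countability. Then $I=\operatorname{colim}P_k$ is injective, and $I/Y=\operatorname{colim}P_k/Y_k$ is ind-pure.

Iterate this construction, starting with $X$. For $s>0$ we have $[P,X^{2r}[s]]=[P,X[2r+s]]=0$, by Lemma 3.3. So we may take $I_X^{2r}=X^{2r}$.

The maps $[Y_{k+1},I]\to[Y_k,I]$ are onto. The Milnor sequence and Lemma 3.3 now give the first formula of (7.1). Testing on pure objects shows that $\bigoplus_wI\langle w\rangle[-w]$ is also the product. The second formula then follows from (2.2). ∎

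### 7.2. Any model is a deformation of $B$

Let $\mathfrak d$ be a pretriangulated dg category over $\mathbb Q$, with a triangulated equivalence $H^0\mathfrak d\simeq\mathrm{Ho}(\mathrm{Sp}^G_{\mathbb Q})$. We use the equivalence to identify objects. Let $B'\subset\mathfrak d$ be the full subcategory on the objects $vX$, for $X\in B$. Put $\mathsf H=H^*B$.

We use standard facts about minimal models, homotopy transfer and twisted complexes [Se, Chapter I].

**Proposition 7.2.** *The category $B'$ has a minimal model $(\mathsf H,\mu)$ with $\mu=\sum_{k\ge0}\mu^{(k)}$, where:*

* *$\mu^{(k)}$ lowers weight by $k$;*
* *$\mu^{(0)}$ is a weight-graded minimal model of $B$;*
* *for $k>0$, $\mu^{(k)}$ has no components of arity $\le2$.*

*Proof.* Let $\mathcal I$ be the graded category of the objects $vI^s_X$. By (7.1), its morphisms of degree $n$ are the groups $[I,J\langle n\rangle]$. Give these weight $n$. The model $\mathfrak d$ puts a strictly unital minimal $A_\infty$-structure on $\mathcal I$. Its operation of arity $a$ lowers weight by $a-2$.

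By the triangles of Lemma 7.1, $vX$ is represented by a one-sided twisted complex
$$T_X=\Big(\bigoplus_svI_X^s[-s],\ \delta_1+\delta_2+\cdots\Big).$$
Here $\delta_k$ raises $s$ by $k$ and has weight $1-k$. Up to sign, $\delta_1$ is the differential of the resolution $I_X^\bullet$.

No operation on the complexes $\mathrm{Hom}(T_X,T_Y)$ raises weight. The weight-preserving part is the dg category of the complexes $I^\bullet_X$. That dg category is a weight-graded model of $B$. To see this, do the same construction in $\mathcal C$: all higher operations and all $\delta_k$ with $k>1$ then vanish for weight reasons.

*Claim.* For $e\in[X,Y\langle w\rangle[s]]$, the morphism $v(e)$ has a representing cocycle of weights $\le w$ whose weight-$w$ part represents $\pm e$.

By Lemma 3.3 we may assume $0\le s\le2r$. By (7.1), $e$ lifts to $e'\colon X\to Y^s\langle w\rangle$. Let $T_Y^{\ge s}$ be the part of $T_Y$ with indices $\ge s$; it represents $vY^s[-s]$. Represent $v(e')$ by a cocycle $x\in\mathrm{Hom}(T_X,T_Y^{\ge s})$ of degree $w+s$.

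For the weight-preserving differential, the cohomology of this complex in degree $w+s$ and weight $w'$ is $[X,Y^s\langle w'\rangle[w-w']]$. It vanishes for $w'>w$, by Lemma 3.3. After subtracting coboundaries, $x$ therefore has weights $\le w$.

The only component of $x$ with target $I_Y^s$ is now a map $I_X^0\to I_Y^s\langle w\rangle$. Project $x$ to $I_Y^s$ and use that $v$ is faithful. This shows that the restriction of that component to $X$ is, up to sign, the composite of $e'$ with $Y^s\to I^s_Y$. The claim follows.

Now transfer the structure to $\mathsf H$, along a weight-preserving contraction for the weight-preserving differential. In each degree only finitely many weights occur, so the transfer converges. We obtain $\mu=\sum_k\mu^{(k)}$, with $\mu^{(0)}$ a minimal model of $B$.

By the claim, every homogeneous element of $\mathsf H$ is the top-weight term of a $\mu_1$-cocycle. Hence $\mu_1=0$. The claim also shows that $e\mapsto v(e)$ is a linear automorphism $\kappa$ of $\mathsf H$ which does not raise weight and has invertible weight-preserving part.

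Since $v$ and the given equivalence are functors, $\kappa$ carries the composition of $H^*B$ to $\mu_2$. Transport $\mu$ along $\kappa$. Then $\mu_2$ preserves weight, as required. ∎

### 7.3. The deformation is trivial

**Proposition 7.3.** *The dg categories $B'$ and $B$ are quasi-equivalent.*

*Proof.* Suppose that $\mu=\mu^{(0)}+\mu^{(k)}+\cdots$ with $k>0$. The $A_\infty$-relations say that $\mu^{(k)}$ is a Hochschild cocycle for $\mu^{(0)}$, and it lies in $F^3$. By Theorem 6.2 there is a cochain $f=(f_1,f_2,\dots)$ of weight $-k$, with no component of arity $0$, such that
$$[f,\mu^{(0)}]=-\mu^{(k)}.$$
In arity $2$, this equation says that $f_1$ is a derivation of $\mu_2$.

View $f$ as a coderivation of degree $0$ of the bar construction. The levels of $\mathsf H$ lie in $[0,2r]$. So tensors of fixed degree and bounded length have bounded weight, and $f$ is locally nilpotent. Replace $\mu$ by the isomorphic structure $e^f\mu e^{-f}$.

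This leaves $\mu^{(0)}$ unchanged and makes the terms $\mu^{(1)},\dots,\mu^{(k)}$ zero. It introduces no operation of arity $0$ or $1$. It also leaves $\mu_2$ unchanged, because $e^{f_1}$ is an automorphism of $\mu_2$. We can therefore repeat the step with $k+1$.

By the bound on levels, in each arity only finitely many of these isomorphisms differ from the identity. Their infinite composite is an $A_\infty$-isomorphism $(\mathsf H,\mu)\cong(\mathsf H,\mu^{(0)})$. ∎

**Proof of Theorem A.** In case (1), the homotopy category has coproducts, a set of compact generators, and rational morphism groups. So the $\infty$-category is compactly generated [Lu, §1.4.4], and it is the derived category of a small dg category $\mathfrak a$ over $\mathbb Q$ [SS, Sh2]. In case (2), the model category is Quillen equivalent to modules over such an $\mathfrak a$; see [SS, Sh2] and [BR, §2].

Take $\mathfrak d$ to be the dg category of cofibrant $\mathfrak a$-modules. By Lemma 3.1(1), the objects of $B'$ are compact generators. By Morita theory [Kel, SS], $\mathfrak a$-modules are Quillen equivalent to $B'$-modules. By Proposition 7.3, these are Quillen equivalent to $B$-modules.

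The same argument applies to rational $G$-spectra themselves, and both statements follow. ∎
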